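\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\out}{N_{\rm out}}
\DeclareMathOperator{\tr}{tr}

\title{Trapped one-dimensional fermions are asymptotically $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state of $N$ particles on the line with the Calogero--Sutherland interaction, at any coupling $\beta>0$ and in a general smooth confining potential. The case $\beta=2$ is that of free fermions. Suppose that the Fermi energy is a regular value of the potential. For one well, we prove that after a change of variable applied to each particle, the law of the particles is within $\O(1/N)$, in total variation, of a $\beta$-ensemble. For several wells, it is within the same distance of a mixture of boundedly many products of $\beta$-ensembles, with no non-resonance condition. We deduce a central limit theorem with Luttinger parameter $2/\beta$, rigidity, and bulk and edge universality.
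\end{abstract}

\section{Introduction}

\paragraph{Calogero--Sutherland fermions.}
Let $V\in C^\infty(\R,\R)$ tend to $+\infty$ at infinity, let $\beta>0$, and consider
\begin{equation}\label{H}
H=\sum_{i=1}^N\big(-\hbar^2\partial_i^2+V(x_i)\big)+\frac{\beta(\beta-2)}2\sum_{i<k}\frac{\hbar^2}{(x_i-x_k)^2}.
\end{equation}
As usual, wave functions vanish like $|x_i-x_k|^{\beta/2}$ at collisions. Precisely, with $\A(x)=\prod_{i<k}|x_i-x_k|$, the operator $H$ is defined on symmetric $L^2$ functions by closing the form
\[
\mathcal E(\A^{\beta/2}\varphi)=\int_{\R^N}\Big(\hbar^2|\nabla\varphi|^2+\sum_iV(x_i)\varphi^2\Big)\A^\beta\,\dd x,\qquad \varphi\in C_c^\infty(\R^N)\text{ symmetric}.
\]
Multiplication by the sign of the Vandermonde determinant gives the fermionic picture. Let $\Psi\ge0$ be the normalised ground state and $E_0$ its energy. We study the point process $\X=\sum_i\delta_{x_i}$ under $\mathbb P=\Psi^2\dd x$.

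Fix a regular value $\mu>\min V$ of $V$. The droplet $\D=\{V\le\mu\}$ is a union of disjoint intervals $\D_j=[x_j^-,x_j^+]$, $1\le j\le\ell$. Set
\[
\rho=\frac2{\pi\beta}(\mu-V)_+^{1/2},\qquad Z_j=\int_{\D_j}\rho,\qquad Z=\sum_jZ_j,\qquad \omega_j=\pi\Big(\int_{\D_j}(\mu-V)^{-1/2}\Big)^{-1}.
\]
We let $\hbar\to0$ with $|N-Z/\hbar|\le C_0$, for a fixed $C_0$. For $\beta=2$ this includes the determinantal process of the projector $\mathbf 1_{(-\infty,\mu]}(-\hbar^2\partial^2+V)$, by the Bohr--Sommerfeld rule.

The $\beta$-ensemble with $n$ points and potential $U$ is the probability measure
\[
\mathbb Q_{n,U}(\dd\lambda)\propto\prod_{i<k}|\lambda_i-\lambda_k|^\beta\,e^{-\frac{\beta n}2\sum_iU(\lambda_i)}\dd\lambda .
\]
For quadratic $V$, the law $\mathbb P$ is a Gaussian $\beta$-ensemble \cite{Cal,Sut}. Exact identities of this kind hold only for special potentials; see the list in \cite{SLMS2}. For general $V$ and $\beta=2$, Deleporte and Lambert used semiclassical analysis of the projector to obtain the Sine and Airy limits \cite{DL1} and a central limit theorem \cite{DL2}. Their limiting variance depends on the classical motion in the well, whereas that of a one-cut $\beta$-ensemble depends only on the support \cite{Joh}. For $\beta\ne2$ there is no determinantal structure, and we know of no earlier fluctuation theorem for general $V$. Luttinger liquid theory predicts Gaussian fluctuations with parameter $2/\beta$ \cite{Hal,BD,SLMS2}.

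\paragraph{Main results.}
We show that the identity with a $\beta$-ensemble holds asymptotically for every $V$, in the coordinate
\begin{equation}\label{zeta}
\zeta_j(x)=\cos\Big(\omega_j\int_x^{x_j^+}(\mu-V)^{-1/2}\Big),\qquad x\in\D_j .
\end{equation}
This is the cosine of the classical angle variable at energy $\mu$. It extends to an increasing diffeomorphism of $\R$. The image of $Z_j^{-1}\rho|_{\D_j}$ under $\zeta_j$ is the equilibrium measure of a smooth, regular, one-cut potential $U_j$, which does not depend on $\beta$ or $\hbar$. These objects are constructed in Section~\ref{sec:jastrow}.

\begin{theorem}[One-cut case]\label{thm:one}
Let $\beta>0$ and $\ell=1$. There are diffeomorphisms $\zeta_\hbar=\zeta_1+\O(\hbar)$ of $\R$, with an error bounded in every $C^k$, such that the following holds. If $\pi_N$ is the density of $(\zeta_\hbar^{-1}(\lambda_i))_{i\le N}$ under $\mathbb Q_{N,U_1}$, then
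\[
\|\Psi-\sqrt{\pi_N}\|_{L^2(\R^N)}\le C/N .
\]
In particular, the law of $(\zeta_\hbar(x_i))_{i\le N}$ is within $C/N$ of $\mathbb Q_{N,U_1}$ in total variation.
\end{theorem}

The comparison covers all events at once, so a limit theorem for $\mathbb Q_{N,U_1}$, at any scale, is also one for the fermions. To our knowledge this is new even for $\beta=2$.

For several wells, let $\n=(n_1,\dots,n_\ell)$ denote a vector of integers with sum $N$, and write $\nu_j=n_j-Z_j/\hbar$.

\begin{theorem}[Multi-cut case]\label{thm:multi}
Let $\beta>0$ and $\ell\ge1$. There is a constant $R$ such that, with $\mathcal N=\{\n:|\nu|\le R\}$, the following holds.
\begin{enumerate}
\item There are diffeomorphisms $\zeta_{j,\n}=\zeta_j+\O(\hbar)$ and probability weights $(p_\n)_{\n\in\mathcal N}$ with
\[
\Big\|\Psi-\Big(\sum_{\n\in\mathcal N}p_\n\pi_\n\Big)^{1/2}\Big\|_{L^2(\R^N)}\le C/N .
\]
Here $\pi_\n$ is the symmetric density of the union of $\ell$ independent configurations, the $j$-th being the image of $\mathbb Q_{n_j,U_j}$ under $\zeta_{j,\n}^{-1}$.
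\item There are constants $d_j$, which vanish if $\beta=2$, such that $Q(\n)=\sum_j(\frac\beta2\omega_j\nu_j^2+d_j\nu_j)$ satisfies
\[
\sqrt{p_\n}\,\big(Q(\n)-\min Q\big)\le C\hbar .
\]
\item For some constants $e_0,e_1$,
\[
E_0=\mu N-\frac4{3\pi\beta\hbar}\int(\mu-V)_+^{3/2}+e_0+\hbar(e_1+\min Q)+\O(\hbar^2).
\]
\end{enumerate}
\end{theorem}

Thus, if $Q$ has a single minimiser up to a margin much larger than $\hbar$, the populations of the wells are asymptotically deterministic and the wells are asymptotically independent. This differs from multi-cut $\beta$-ensembles, where the populations follow a discrete Gaussian law \cite{Shc13}.

For a test function $f$, put
\[
\hat f_{j,k}=\frac1\pi\int_0^\pi f\big(\zeta_j^{-1}(\cos\theta)\big)\cos(k\theta)\,\dd\theta,\qquad \Sigma^2(f)=\sum_{j=1}^\ell\sum_{k\ge1}k\,\hat f_{j,k}^{\,2}.
\]
For $\ell=1$, $\Sigma^2(f)$ is the free-fermion variance of \cite{DL2}.

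\begin{theorem}[Central limit theorem]\label{thm:clt}
There is a linear functional $m$, which vanishes if $\beta=2$, such that for $f\in C_c^\infty(\R,\R)$ and locally uniformly in $\eta\in\mathbb C$,
\[
\E\exp\Big(\eta\X(f)-\frac\eta\hbar\int f\rho\Big)=\exp\Big(\eta\,m(f)+\frac{\eta^2}\beta\Sigma^2(f)\Big)\sum_{\n\in\mathcal N}p_\n\,e^{\eta\sum_j\nu_j\hat f_{j,0}}+o(1).
\]
In particular, if $\ell=1$, then $\X(f)-\E\X(f)$ converges in law, with all moments, to a centred Gaussian variable of variance $\frac2\beta\Sigma^2(f)$.
\end{theorem}

\begin{example}
Let $V=x^4-x^2$ and $-\frac14<\mu<0$. By symmetry, $Q$ has one minimiser for even $N$. For odd $N$ it has two, whose weights tend to $\frac12$. For every $\beta$, the limit along even $N$ is therefore Gaussian. Along odd $N$ it is a mixture of two Gaussian laws, which is not Gaussian if $\hat f_{1,0}\ne\hat f_{2,0}$.
\end{example}

\begin{cor}[Local statistics]\label{cor:local}
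Let $\ell=1$, order the particles as $x_1<\dots<x_N$, and define $\gamma_i\in\D$ by $\int_{-\infty}^{\gamma_i}\rho=Zi/N$. Fix $\epsilon>0$ and $r\ge1$.
\begin{enumerate}
\item With probability $1-\O(N^{-2})$, one has $|x_i-\gamma_i|\le N^{-2/3+\epsilon}\min(i,N+1-i)^{-1/3}$ for all $i$.
\item The variables $\big(4V'(x_1^+)/(\beta\hbar)^2\big)^{1/3}(x_1^+-x_{N+1-k})$, $k\le r$, converge in law to the $r$ lowest eigenvalues of the stochastic Airy operator with parameter $\beta$.
\item For $\epsilon N\le i\le(1-\epsilon)N$, the gaps $\hbar^{-1}\rho(\gamma_i)(x_{i+k}-x_i)$, $k\le r$, have asymptotically the same law as the corresponding gaps of the Gaussian $\beta$-ensemble, normalised to unit density.
\end{enumerate}
\end{cor}

\paragraph{Proof strategy and additional comments.}
We do not use one-particle eigenfunctions. The square root of the density of a $\beta$-ensemble, in any coordinate, is a Jastrow wave function. Its local energy is a cubic polynomial in $\xi=\X-\rho/\hbar$. The choice of $U_j$ removes the linear term. The coordinate \eqref{zeta} makes the quadratic term depend only on the populations of the wells. This gives quasimodes with error $\O(\hbar^2)$.

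The main task is to show that $H$ has a gap of order $\hbar$ on the orthogonal complement of these quasimodes, although its energy is of order $\hbar^{-1}$. We first prove a pointwise Thomas--Fermi lower bound, by writing a three-body kernel as the trace of the cube of a positive operator. We then turn the loop equation into a quadratic form inequality and iterate it, which shows that $\xi=\O(1)$ in low-energy states. Finally, a regular one-cut $\beta$-ensemble is uniformly log-concave on a convex neighbourhood of its quantiles, and this gives the gap.

Several ideas come from earlier work. Long-range Jastrow factors were introduced to describe phonons in \cite{RC}. The angle variable appears in \cite{BD,SLMS1,DL2}. Localising first and then expanding to second order is the scheme of Bogoliubov theory \cite{LNSS}. The iteration of loop equations follows \cite{Joh,BG}, and small changes of variables in $\beta$-ensembles are used in \cite{Shc14,BFG}. The convexity lemma is related to the convexification in \cite{BEY}. Luttinger liquid behaviour has been proved by other methods for translation-invariant lattice models, at weak coupling \cite{BM} or with the help of integrability \cite{DKLM}.

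Our argument needs the inverse-square form of the interaction and does not cover critical values of $\mu$. It does not determine the weights $p_\n$ at an asymmetric resonance.

\paragraph{Organisation of the paper.}
Section~\ref{sec:jastrow} computes local energies and collects facts on $\beta$-ensembles. Section~\ref{sec:apriori} contains the a priori bound on $H$. Theorems~\ref{thm:one} and~\ref{thm:multi} are proved in Section~\ref{sec:main}, and their consequences in Section~\ref{sec:fluct}.

\section{Jastrow states}\label{sec:jastrow}

From now on $g=\beta/2$, $\mu=0$ (subtract a constant from $V$), and $\hbar$ is small. Constants $c,C>0$ do not depend on $\hbar$.

\subsection{Notation and local energy}

We write $f[x,y]$ and $f[x,y,z]$ for divided differences, and $C_b^\infty$ for smooth functions that are bounded with all their derivatives. Put
\[
L=\hbar\X,\qquad \xi=\X-\rho/\hbar,\qquad \|\xi\|_s=\sup\{|\xi(f)|:\|f\|_{C^s(\R)}\le1\}\quad(s\ge1).
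\]
The norm $\|\xi\|_s$ decreases with $s$ and is a $\sqrt N$-Lipschitz function of $x\in\R^N$. Integrating one variable at a time gives $|\int k\,\dd\xi^{\otimes p}|\le C\|k\|_{C^{ps}}\|\xi\|_s^p$. If $B$ is a compact interval and $\xi$ is random, then
\begin{equation}\label{fourier}
\big\|\|\xi\|_{s+2}\big\|_{L^p}\le C\sup_{\|f\|_{C^s}\le1}\|\xi(f)\|_{L^p}+C\big\||\xi|(\R\setminus B)\big\|_{L^p}.
\end{equation}
Indeed, a test function agrees on $B$ with a periodic one whose Fourier coefficients are $\O(k^{-s-2})$, and Minkowski's inequality applies.

The functions $\A^g\varphi$, with $\varphi$ symmetric, Lipschitz and compactly supported, are a form core. We check all form inequalities on them. We use the IMS formula: if $\chi_1,\chi_2$ are symmetric and Lipschitz with $\chi_1^2+\chi_2^2=1$, then
\[
\mathcal E(\Phi)=\mathcal E(\chi_1\Phi)+\mathcal E(\chi_2\Phi)-\hbar^2\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\Phi^2 .
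\]

Given a smooth symmetric kernel $K$ and a smooth function $\phi$, define
\[
S=\frac12\sum_{i,k}K(x_i,x_k)+\frac1\hbar\sum_i\phi(x_i),\qquad \Psi_S=\A^ge^S,\qquad w_L=\phi'+\int\partial_1K(\cdot,y)L(\dd y).
\]
The function $\Psi_S$ need not be square integrable. Set also
\begin{align*}
\mathcal F(L)&=\int(V-w_L^2)\,\dd L-g\iint w_L[x,y]\,\dd L\,\dd L,\\
\Lambda_L(v)&=2\int v\,w_L\,\dd L+g\iint v[x,y]\,\dd L\,\dd L,\qquad J(x,y)=\frac g{x-y}+\partial_1K(x,y).
\end{align*}

\begin{lem}\label{lem:local}
One has $\mathcal E(\varphi\Psi_S)=\int(\hbar^2|\nabla\varphi|^2+\mathcal V_S\varphi^2)\Psi_S^2$, where
\begin{equation}\label{local}
\mathcal V_S=\hbar^{-1}\mathcal F(L)+(g-1)\int w_L'\,\dd L-\hbar\int\partial_1\partial_2K(x,x)\,L(\dd x).
\end{equation}
The polynomial $\mathcal F$ has linear kernel $V-\phi'^2$. Its quadratic and cubic kernels are the symmetrisations of $-2\phi'(x)J(x,y)$ and $-J(x,y)J(x,z)$, which extend smoothly to the diagonals. Finally, for the vector field $\mathbf v=(v(x_i))_{i\le N}$,
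\begin{equation}\label{div}
\mathcal B_v:=\hbar\,\Psi_S^{-2}\operatorname{div}(\Psi_S^2\mathbf v)=\hbar^{-1}\Lambda_L(v)+(1-g)\int v'\,\dd L .
\end{equation}
\end{lem}

\begin{proof}
Since $\A^\beta\in W^{1,1}_{\rm loc}$ for all $\beta>0$, we can integrate by parts without boundary terms. This gives the first identity with
\[
\mathcal V_S=\X(V)-\hbar^2\Big(|\nabla S|^2+\Delta S+g\sum_{i\ne k}\frac{\partial_iS-\partial_kS}{x_i-x_k}\Big).
\]
Now $\partial_iS=w_L(x_i)/\hbar$ and $\partial_i^2S=w_L'(x_i)/\hbar+\partial_1\partial_2K(x_i,x_i)$. Adding and subtracting the terms $i=k$ yields \eqref{local}, and \eqref{div} is obtained in the same way. For the kernels, expand $J$ and use that the symmetrisation of $(x-y)^{-1}(x-z)^{-1}$ is zero.
\end{proof}

\subsection{Regular one-cut ensembles}\label{sec:beta}

Let $\sigma_0=\frac1\pi(1-\lambda^2)_+^{1/2}$, and let $h$ be smooth and positive on an open interval containing $[-1,1]$. On this interval define
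\begin{equation}\label{defu}
\sigma=h\sigma_0,\qquad u(\lambda)=\lambda h(\lambda)-\int h[\lambda,y]\,\sigma_0(\dd y),\qquad \Xi v=uv-\int v[\cdot,y]\,\sigma(\dd y).
\end{equation}
The Stieltjes transform of $\sigma_0$ is $z-\sqrt{z^2-1}$, so
\begin{equation}\label{equil}
u(\lambda)-\mathrm{p.v.}\!\int\frac{\sigma(\dd y)}{\lambda-y}=\operatorname{sgn}(\lambda)\,h(\lambda)(\lambda^2-1)_+^{1/2}.
\end{equation}
The inversion of $\Xi$ is classical; we recall it.

\begin{lem}\label{lem:master}
For smooth $f$, let $\bar f=\int_{-1}^1\frac{f(y)\dd y}{\pi\sqrt{1-y^2}}$ and $v=\frac1h\int_{-1}^1\frac{f[\cdot,y]\dd y}{\pi\sqrt{1-y^2}}$. Then $\Xi v=f-\bar f$, and $\|v\|_{C^k}\le C\|f\|_{C^{k+1}}$ on compact subintervals containing $[-1,1]$. In particular $\Xi(1/h)=\lambda$.
\end{lem}

\begin{proof}
By the Leibniz rule, $\Xi v=\lambda hv-\int(hv)[\cdot,y]\sigma_0(\dd y)$. If $f=T_k$ is a Chebyshev polynomial with $k\ge1$, then $hv=T_k'/k$ and this expression equals $T_k$. The bound is immediate, and the identity extends to smooth $f$ by density of polynomials.
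\end{proof}

Suppose now that $h$ is defined on $\R$ and is constant near infinity, that $\sigma$ has mass one, and that $U'=2u$. We call such a potential $U$ \emph{regular}. It grows quadratically and $U''$ is bounded. By \eqref{equil}, its equilibrium measure is $\sigma$, and the Euler--Lagrange inequality is strict outside $[-1,1]$.

Order the points, and let $\bar\gamma_i$ be the $i/n$-quantile of $\sigma$. We use the rigidity theorem of Bourgade, Erd\H os and Yau \cite[Theorem 2.4]{BEY}, which holds for all $\beta>0$ and applies to such potentials. For each $\epsilon>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{rigid}
\mathbb Q_{n,U}\big(\exists i:\ |\lambda_i-\bar\gamma_i|>n^{-2/3+\epsilon}\min(i,n+1-i)^{-1/3}\big)\le e^{-n^c}.
\end{equation}

\begin{lem}\label{lem:convex}
Let $U$ be regular. There are $\delta,c>0$ such that, for large $n$, the Hessian of minus the logarithm of the density of $\mathbb Q_{n,U}$ is at least $cn$ on the convex set
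\[
\mathcal C_\delta=\{\lambda_1<\dots<\lambda_n:\ |\lambda_i-\bar\gamma_i|<\delta\ \text{for all }i\}.
\]
Moreover, every moment of $\|\sum_i\delta_{\lambda_i}-n\sigma\|_6$ is bounded uniformly in $n$.
\end{lem}

\begin{proof}
Let $b=1/h$ and $b_i=b(\lambda_i)>0$. We have $(y_i-y_k)^2\ge(b_i-b_k)(y_i^2/b_i-y_k^2/b_k)$. Hence, for any $\epsilon>0$, the Hessian evaluated at $y\in\R^n$ is
\[
\beta\sum_{i<k}\frac{(y_i-y_k)^2}{(\lambda_i-\lambda_k)^2}+\beta n\sum_iu'(\lambda_i)y_i^2\ \ge\ \beta n\sum_i\frac{y_i^2}{b_i}\Big(u'(\lambda_i)b_i+\frac1n\sum_k\frac{b_i-b_k}{(\lambda_i-\lambda_k)^2+\epsilon^2}\Big).
\]
Write $b(\lambda)-b(y)=b'(\lambda)(\lambda-y)-b[\lambda,\lambda,y](\lambda-y)^2$. Since $\sigma$ is H\"older continuous, \eqref{equil} shows that, uniformly on $[-1,1]$ as $\epsilon\to0$,
\[
u'(\lambda)b(\lambda)+\int\frac{b(\lambda)-b(y)}{(\lambda-y)^2+\epsilon^2}\,\sigma(\dd y)\ \longrightarrow\ (ub)'(\lambda)-\int b[\lambda,\lambda,y]\,\sigma(\dd y)=(\Xi b)'(\lambda)=1 .
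\]
Fix $\epsilon$ so that the left side is at least $3/4$ on $[-1,1]$. The kernel is now smooth. For small $\delta$ and large $n$, the bracket in the Hessian bound is therefore at least $1/2$ on $\mathcal C_\delta$. This proves the first claim.

By the Brascamp--Lieb inequality \cite{BL}, $\mathbb Q_{n,U}(\cdot\,|\,\mathcal C_\delta)$ satisfies a Poincar\'e inequality with constant $C/n$. Let $\xi_n=\sum\delta_{\lambda_i}-n\sigma$ and $\|f\|_{C^4}\le1$. As $\xi_n(f)$ is $\sqrt n$-Lipschitz, its centred moments under this measure are bounded. By \eqref{rigid} the conditioning can be removed.

To bound the mean, take a compactly supported $v$, bounded in $C^3$, with $\Xi v=f-\bar f$ on $[-2,2]$. Integration by parts gives the loop equation
\[
\beta\,\E\,\xi_n(\Xi v)=\frac1n\,\E\Big[g\iint v[x,y]\,\dd\xi_n\,\dd\xi_n+(1-g)\sum_iv'(\lambda_i)\Big].
\]
By \eqref{rigid}, outside an event of probability $e^{-n^c}$ all points lie in $[-2,2]$ and $\|\xi_n\|_1\le n^{1/4}$. Thus $\E\,\xi_n(f)=\O(1)$. We conclude with \eqref{fourier}.
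\end{proof}

\subsection{The angle variable}\label{sec:angle}

Fix disjoint compact intervals $I_j$ containing $\D_j$ in their interiors, and let $I=\bigcup_jI_j$. For a configuration, set
\[
\out=\X(\R\setminus I),\qquad \nu_j=\X(I_j)-Z_j/\hbar .
\]
Testing $\xi$ against a function that vanishes on $\D$ gives $\out\le C\|\xi\|_1$.

Let $V_0$ be smooth, equal to $V$ near $\D$, and such that $0<V_0\le V$ outside $\D$. Extend \eqref{zeta} to a neighbourhood of $I_j$ by $\zeta_j(x)=\pm\cosh(\omega_j\int_{x_j^\pm}^xV_0^{-1/2})$ on the right and left of $\D_j$. Near an endpoint $x_0$, the function $\operatorname{sgn}(V_0(x))(\int_{x_0}^x|V_0|^{-1/2})^2$ is smooth with a simple zero, as the substitution $y=x_0+t(x-x_0)$ shows. Since $\cosh\sqrt z$ is entire, $\zeta_j$ is smooth, $\zeta_j'>0$, and
\begin{equation}\label{ode}
\zeta_j'^2\,V_0=\omega_j^2(\zeta_j^2-1).
\end{equation}
Let $a_j=\zeta_j'^2\circ\zeta_j^{-1}$ and $h_j=\omega_j/(ga_j)$, and define $\sigma_j,u_j,\Xi_j$ by \eqref{defu}. By \eqref{ode}, $\sigma_j$ is the image of $\rho|_{\D_j}$ under $\zeta_j$. By Lemma~\ref{lem:master},
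\begin{equation}\label{key}
\Xi_ja_j=\frac{\omega_j}g\,\lambda .
\end{equation}
The objects in the theorems correspond to $V_0=V$. In that case we extend $\zeta_j$ from $I_j$ to a diffeomorphism of $\R$, and $h_j$ to a positive function that is constant near infinity. Then $U_j$ is the regular potential associated with $h_j/Z_j$.

Choose a symmetric $K\in C_c^\infty(\R^2)$ that equals $g\log\zeta_j[x,y]$ near $I_j\times I_j$, and $-g\log|x-y|$ near $I_j\times I_k$ for $j\ne k$. Then
\begin{equation}\label{J}
J(x,y)=\frac{g\,\zeta_j'(x)}{\zeta_j(x)-\zeta_j(y)}\ \text{ on }I_j\times I_j,\qquad J=0\ \text{ on }I_j\times I_k .
\end{equation}
Near $I_j$, set $\phi'=-g\,\zeta_j'\cdot u_j\circ\zeta_j$, and let
\[
F=\phi'+\mathrm{p.v.}\!\int J(\cdot,y)\rho(\dd y).
\]
By \eqref{equil} and \eqref{ode}, $F=0$ on $\D$, and $F^2=V_0$ on the rest of a neighbourhood of $I$. Outside $\D$, choosing $\phi'$ amounts to choosing $F$. We multiply $F$ by a cutoff equal to $1$ near $I$. This extends $\phi'$ to a function in $C_b^\infty(\R)$ with $F^2\le V_0$ outside $\D$.

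Let $S$ be the resulting phase and $w=w_\rho$. Define $\Omega=0$ on $\D$ and $\Omega=V-F^2\ge V-V_0$ outside $\D$. Finally, let
\[
E_*=-\frac2{3\pi g\hbar}\int V_-^{3/2}+(g-1)\int w'\rho-\hbar\int\partial_1\partial_2K(x,x)\rho(\dd x),
\]
where $V_-=\max(-V,0)$. This number does not depend on the choice of $I$ or $V_0$.

\begin{prop}\label{prop:expand}
Let $s\ge1$.
\begin{enumerate}
\item There is a linear operator $\mathcal M$, bounded from $C^{k+1}(\R)$ to $C^k(\R)$ for each $k$, with
\begin{equation}\label{Lambda}
\hbar^{-1}\Lambda_L(v)=-2\,\xi(\mathcal Mv)+\O\big(\hbar\|v\|_{C^{2s+1}}\|\xi\|_s^2\big).
\end{equation}
For each smooth $f$ there is $v\in C_c^\infty$ with $\mathcal Mv=f-\hat f_{j,0}$ on $I_j$ for all $j$, and $\|v\|_{C^k}\le C\|f\|_{C^{k+1}}$.
\item There is $f_*\in C_b^\infty$, which vanishes if $g=1$, with
\begin{equation}\label{expand}
\mathcal V_S=E_*+\X(\Omega)+\hbar\Big(g\sum_j\omega_j\nu_j^2+\xi(f_*)\Big)+\O\Big(\hbar\out\|\xi\|_1+\hbar^2(1+\|\xi\|_s)^3\Big).
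\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We have $F=w+g\,\mathrm{p.v.}\int\frac{\rho(\dd y)}{\cdot-y}$. Hence $\Lambda_\rho(v)=2\int vF\rho=0$ for all $v$. Expanding $\Lambda_L$ at $L=\rho+\hbar\xi$ gives \eqref{Lambda} with
\[
-\mathcal Mv(x)=v(x)\phi'(x)+\int\big(v(x)J(x,y)+v(y)J(y,x)\big)\rho(\dd y).
\]
By \eqref{J}, on $I_j$ this reads
\begin{equation}\label{MXi}
\mathcal Mv=g\,(\Xi_j\tilde v)\circ\zeta_j,\qquad \tilde v=(\zeta_j'v)\circ\zeta_j^{-1}.
\end{equation}
Lemma~\ref{lem:master} and a cutoff outside $I$ give the rest of the first claim.

We now expand $\mathcal F(\rho+\hbar\xi)$. Apart from $V$, all its kernels belong to $C_b^\infty$.

\emph{Linear term.} The variation of $w_L$ contributes $-\Lambda_\rho(w_L-w)=0$. The kernel is therefore $V-w^2-2g\int w[\cdot,y]\rho(\dd y)$. Let $G(z)=\int\frac{\rho(\dd y)}{z-y}$. The identity $\Lambda_\rho((z-\cdot)^{-1})=0$ reads $gG(z)^2=-2\int\frac{w(y)\rho(\dd y)}{z-y}$. Letting $z\to x+i0$, we obtain
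\[
w(x)^2+2g\int w[x,y]\rho(\dd y)=\big(w(x)+gG(x+i0)\big)^2=F(x)^2-\pi^2g^2\rho(x)^2 .
\]
So the linear kernel is $\Omega$, and $\xi(\Omega)=\X(\Omega)$.

\emph{Constant term.} From $\Lambda_\rho(w)=0$ we get $\mathcal F(\rho)=\int(V+w^2)\rho$. Integrating the linear kernel against $\rho$ gives $\int(V+3w^2)\rho=0$. Hence $\mathcal F(\rho)=\frac23\int V\rho=-\frac2{3\pi g}\int V_-^{3/2}$.

\emph{Quadratic term.} By Lemma~\ref{lem:local} and \eqref{J}, the quadratic and cubic kernels of $\mathcal F$ vanish at points of $I$ that are not all in the same $I_j$. On $I_j$, in the variable $\lambda=\zeta_j(x)$, they are $g^2(a_ju_j)[\lambda,\lambda']$ and $-\frac{g^2}3a_j[\lambda,\lambda',\lambda'']$. The quadratic kernel $q$ of the expansion at $\rho$ thus vanishes on $I_j\times I_k$ for $j\ne k$. On $I_j\times I_j$, by \eqref{key},
\[
q=g^2\Big((a_ju_j)[\lambda,\lambda']-\int a_j[\lambda,\lambda',y]\,\sigma_j(\dd y)\Big)=g^2(\Xi_ja_j)[\lambda,\lambda']=g\omega_j .
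\]
Separating the particles outside $I$, we find $\iint q\,\dd\xi\,\dd\xi=g\sum_j\omega_j\nu_j^2+\O(\out\|\xi\|_1)$.

The cubic term of $\hbar^{-1}\mathcal F$ is $\O(\hbar^2\|\xi\|_s^3)$. Expanding the last two terms of \eqref{local} gives \eqref{expand}, with $f_*=(g-1)\big(w'+\int\partial_1^2K(y,\cdot)\rho(\dd y)\big)$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

This section proves the following inequality between quadratic forms.

\begin{prop}\label{prop:apriori}
There is an integer $s_*$ such that, for every $s\ge s_*$ and every choice of the intervals $I_j$,
\[
H\ \ge\ E_*+c\,\min\big(1,\ \out+\hbar\|\xi\|_s^2\big)-C\hbar .
\]
\end{prop}

\subsection{A pointwise Thomas--Fermi bound}

\begin{lem}\label{lem:TF}
If $\Phi$ is supported in $\{\|\xi\|_1\ge\hbar^{-19/20}\}$, then $\mathcal E(\Phi)\ge(E_*+1)\|\Phi\|^2$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:local} with $\phi=0$, $K=-\frac g2\log((x-y)^2+\eta^2)$ and $\eta=\hbar^{2/5}$. Then
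\[
\hbar\mathcal V_S=\mathcal F(L)+\O(\hbar^{1/5}),\qquad J(x,y)=\frac{g\eta^2}{(x-y)((x-y)^2+\eta^2)} .
\]
Let $P_\eta(x)=\frac\eta{\pi(x^2+\eta^2)}$. If three numbers have sum zero, the sum of their cubes is three times their product. Applied to $x-y$, $y-z$ and $z-x$, this shows that the symmetrisation of $-J(x,y)J(x,z)$ is
\[
g^2\pi^3\eta\,P_\eta(x-y)P_\eta(y-z)P_\eta(z-x).
\]
For a finite positive measure $L$, let $T_L=\int|P_{\eta/2}(\cdot-x)\rangle\langle P_{\eta/2}(\cdot-x)|\,L(\dd x)$. This is a positive trace class operator on $L^2(\R)$. By the semigroup property of $P_\eta$,
\[
\mathcal F(L)=\int V\dd L+g^2\pi^3\eta\,\tr T_L^3 .
\]

Let $\|f\|_{C^1}\le1$, $t=\hbar^{2/15}$ and $\varrho=(tf-V)_+^{1/2}/(\pi g)$. The function $\varrho$ is supported in a fixed compact set and is uniformly H\"older continuous with exponent $1/2$. The trace Young inequality gives
\[
\tr T_L^3\ge3\tr(T_LT_\varrho^2)-2\tr T_\varrho^3 .
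\]
The function $3\pi\eta P_\eta(y)P_\eta(z)P_\eta(y-z)$ is a probability density on $\R^2$, since $3\pi\eta P_{3\eta}(0)=1$. Under it, $|y|^{1/2}+|z|^{1/2}$ has mean $\O(\eta^{1/2})$. Consequently
\[
g^2\pi^3\eta\,\tr T_L^3\ge\int(tf-V)_+\dd L-\frac2{3\pi g}\int(tf-V)_+^{3/2}-C\eta^{1/2}.
\]
Now $V+(tf-V)_+\ge tf$, and
\[
\frac2{3\pi g}\int(tf-V)_+^{3/2}\le\frac2{3\pi g}\int V_-^{3/2}+t\int f\rho+Ct^{3/2}.
\]
Taking the supremum over $f$, we obtain the pointwise bound
\[
\hbar\mathcal V_S\ge\hbar E_*+\hbar^{2/15}\,\hbar\|\xi\|_1-C\hbar^{1/5}.
\]
On the support of $\Phi$ the middle term is at least $\hbar^{11/60}$, which dominates $\hbar^{1/5}$. The claim follows from Lemma~\ref{lem:local}.
\end{proof}

\subsection{A loop inequality -- Proof of Proposition~\ref{prop:apriori}}

Use the phase $S$ of Section~\ref{sec:angle}, with $V_0$ chosen so that $V_0=V/2$ outside $I$. Then $\X(\Omega)\ge c\,\out$.

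Let $\Phi=\varphi\Psi_S$ be normalised and supported in $\{\|\xi\|_1\le2\hbar^{-19/20}\}$. Write $\langle\cdot\rangle$ for the expectation under $\Phi^2$, and put
\[
\mathcal I=\hbar\int|\nabla\varphi|^2\Psi_S^2,\qquad \mathcal A=\mathcal I+\big\langle\hbar^{-1}\out+|\nu|^2\big\rangle .
\]
We claim that for some absolute $s_*$,
\begin{equation}\label{boot}
\langle\|\xi\|_{s_*}^2\rangle\le C(1+\mathcal A).
\end{equation}

Fix $s\ge1$ and $f$ with $\|f\|_{C^{2s+2}}\le1$. Let $v$ be given by the first part of Proposition~\ref{prop:expand}. Then $\xi(\mathcal Mv)=\xi(f)+\O(|\nu|+\out)$. By \eqref{div} and \eqref{Lambda},
\[
\mathcal B_v=-2\,\xi(f)+\O(\mathcal R_s),\qquad \mathcal R_s=1+|\nu|+\out+\hbar\|\xi\|_s^2 .
\]
Expand $\int|\nabla\varphi-\epsilon\,\xi(f)\,\varphi\,\mathbf v|^2\Psi_S^2\ge0$ and integrate the cross term by parts. This gives
\[
\mathcal I\ge\Big\langle-\epsilon\,\xi(f)\,\mathcal B_v-\epsilon\int f'v\,\dd L-\epsilon^2\xi(f)^2\int v^2\dd L\Big\rangle .
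\]
For a small fixed $\epsilon>0$ we deduce that $\langle\xi(f)^2\rangle\le C(\mathcal I+\langle\mathcal R_s^2\rangle)$. On the support of $\Phi$ we have $\hbar^2\|\xi\|_s^4\le4\hbar^{1/10}\|\xi\|_s^2$, and always $\out^2\le C\hbar^{-1}\out$. By \eqref{fourier},
\[
\langle\|\xi\|_{2s+4}^2\rangle\le C\big(1+\mathcal A+\hbar^{1/10}\langle\|\xi\|_s^2\rangle\big).
\]
Starting from $\|\xi\|_1^2\le C\hbar^{-2}$ and iterating twenty times proves \eqref{boot}.

Let $s\ge s_*$. On the support of $\Phi$, the error in \eqref{expand} divided by $\hbar$ is at most $C\hbar^{1/20}(\hbar^{-1}\out+1+\|\xi\|_s^2)$. Hence, by \eqref{boot},
\begin{align*}
\hbar^{-1}\big(\mathcal E(\Phi)-E_*\big)&\ge c\,\mathcal A-C\langle\|\xi\|_s\rangle-C\hbar^{1/20}(1+\mathcal A)\\
&\ge c\,\mathcal A-C\sqrt{1+\mathcal A}-C\hbar^{1/20}(1+\mathcal A)\ \ge\ c'\big\langle\hbar^{-1}\out+\|\xi\|_s^2\big\rangle-C'.
\end{align*}

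For a general state, use the IMS formula with a partition of unity in the variable $\hbar^{19/20}\|\xi\|_1$, with transition on $[1,2]$. The localisation error is $\O(\hbar^2\cdot\hbar^{19/10}N)=o(\hbar)$. One piece is covered by the last inequality and the other by Lemma~\ref{lem:TF}. This proves Proposition~\ref{prop:apriori}. \qed

\section{The ground state -- Proof of Theorems~\ref{thm:one} and~\ref{thm:multi}}\label{sec:main}

In this section $I$ is fixed, $V_0=V$, and $s\ge\max(s_*,6)$. In particular $\Omega=0$ on $I$. The \emph{sector} $\n$ is the set of configurations in $I^N$ with $n_j$ particles in $I_j$. Let $\mathcal N=\{\n:|\nu|\le R\}$, where $R$ will be chosen in Proposition~\ref{prop:gap}.

\subsection{Quasimodes}

By Proposition~\ref{prop:expand} there are a smooth function $\tau$ and constants $d_j$ such that
\begin{equation}\label{tau}
2\,\mathcal M\tau'+f_*=d_j\quad\text{on }I_j .
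\end{equation}
If $g=1$, we take $\tau=0$ and $d_j=0$. Let $W_j=Z_jU_j/2$, so that $W_j'=u_j$. For $\n\in\mathcal N$, Lemma~\ref{lem:master} provides $t_j\in C_c^\infty(\R)$, affine in $\nu_j$, such that on $\zeta_j(I_j)$,
\begin{equation}\label{tj}
-g\,\Xi_jt_j-\frac{g\nu_j}{Z_j}W_j+\frac{1-g}4\log a_j=\tau\circ\zeta_j^{-1}+\text{const}.
\end{equation}
We define $\zeta_{j,\n}=(\mathrm{id}+\hbar t_j)\circ\zeta_j$. This fixes the densities $\pi_\n$ of Theorem~\ref{thm:multi}.

Condition the $j$-th ensemble to lie in $I_j$, for every $j$. Let $\Psi_\n$ be the square root of the resulting symmetric density, which is supported in the sector $\n$. Let $\chi_0=\prod_i\vartheta(x_i)$, where $\vartheta\in C_c^\infty(\operatorname{int}I,[0,1])$ equals $1$ near $\D$, and put
\[
\widetilde\Psi_\n=\chi_0\Psi_\n/\|\chi_0\Psi_\n\|.
\]
These functions have disjoint supports. Each is $\A^g$ times a smooth, symmetric, compactly supported function, so it lies in the domain of $H$. By \eqref{rigid}, $\|\widetilde\Psi_\n^2-\pi_\n\|_{L^1}\le Ce^{-N^c}$. Since $\nu=\O(1)$ and $\zeta_{j,\n}=\zeta_j+\O(\hbar)$, Lemma~\ref{lem:convex} gives
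\begin{equation}\label{moments}
\int\|\xi\|_s^p\,\Psi_\n^2\le C_p\qquad(p\ge1).
\end{equation}

\begin{prop}\label{prop:quasi}
There is a constant $e$, independent of $\n$ and $R$, such that the following holds with $E_\n=E_*+\hbar(e+Q(\n))$. In the sector $\n\in\mathcal N$, the local energy $\mathcal V_\n$ of $\Psi_\n$ satisfies
\begin{equation}\label{Vn}
|\mathcal V_\n-E_\n|\le C\hbar^2(1+\|\xi\|_s)^3 .
\end{equation}
Moreover, $\|(H-E_\n)\widetilde\Psi_\n\|\le C\hbar^2$.
\end{prop}

\begin{proof}
Write $\lambda_i=\zeta_j(x_i)$ for the particles in $I_j$. In the sector, $\Psi_S$ is proportional to the product over the wells of
\[
\prod_{i<k}|\lambda_i-\lambda_k|^g\prod_ia_j(\lambda_i)^{g/4}e^{-gW_j(\lambda_i)/\hbar}.
\]
Up to a constant, the contribution of the $j$-th well to $\log(\Psi_\n/\Psi_S)$ is therefore
\[
\frac g2\sum_{i,k}\log\big(1+\hbar t_j[\lambda_i,\lambda_k]\big)+\sum_i\Big(-gu_jt_j-\frac{g\nu_j}{Z_j}W_j+\frac{1-g}4\log a_j+\O(\hbar)\Big)(\lambda_i),
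\]
where $\O(\hbar)$ is a one-variable function bounded by $C_k\hbar$ in each $C^k$. Insert $\X=\rho/\hbar+\xi$ in the double sum and use \eqref{tj}. We obtain
\[
\log(\Psi_\n/\Psi_S)=\text{const}+\X(\tau+\hbar\tau_1)+\frac\hbar2\iint r\,\dd\xi\,\dd\xi ,
\]
with $\tau_1$ and $r$ bounded in every $C^k$. Thus $\Psi_\n$ is a Jastrow state, in which $K$ is replaced by $K+\hbar r$ and $w_L$ by $w_L+\hbar\varpi$, where
\begin{equation}\label{varpi}
\varpi=\tau'+\hbar\tau_1'+\hbar\int\partial_1r(\cdot,y)\,\xi(\dd y)=\tau'+\O\big(\hbar(1+\|\xi\|_s)\big)\quad\text{in every }C^k .
\end{equation}
By \eqref{local} and \eqref{Lambda},
\begin{align*}
\mathcal V_\n-\mathcal V_S&=-\Lambda_L(\varpi)+\hbar\int\big((g-1)\varpi'-\varpi^2\big)\dd L+\O(\hbar^2)\\
&=2\hbar\,\xi(\mathcal M\tau')+\hbar e+\O\big(\hbar^2(1+\|\xi\|_s)^3\big),
\end{align*}
with $e=\int((g-1)\tau''-\tau'^2)\rho$. Adding \eqref{expand} and using \eqref{tau} gives \eqref{Vn}.

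Finally,
\[
(H-E_\n)(\chi_0\Psi_\n)=\Big((\mathcal V_\n-E_\n)\chi_0-\hbar^2\big(\Delta\chi_0+2\nabla\log\Psi_\n\cdot\nabla\chi_0\big)\Big)\Psi_\n .
\]
The first term has norm $\O(\hbar^2)$, by \eqref{moments}. Since $\chi_0$ is symmetric, the ratios $(\partial_i\chi_0-\partial_k\chi_0)/(x_i-x_k)$ are bounded. The coefficient in the second term is therefore bounded by a power of $N$. It vanishes outside an event of probability $Ce^{-N^c}$, by \eqref{rigid}.
\end{proof}

\subsection{The spectral gap}

Let $E_{\min}=E_*+\hbar(e+\min Q)$, the minimum being over all $\n$ with sum $N$. Since $|N-Z/\hbar|\le C_0$, we have $|\min Q|\le C$, and the minimisers belong to $\mathcal N$ if $R$ is large.

\begin{prop}\label{prop:gap}
If $R$ is large enough, then $\mathcal E(\Phi)\ge(E_{\min}+c\hbar)\|\Phi\|^2$ for every $\Phi$ in the form domain that is orthogonal to all the $\widetilde\Psi_\n$, $\n\in\mathcal N$.
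\end{prop}

\begin{proof}
Let $\delta$ be as in Lemma~\ref{lem:convex} for all the $U_j$. Choose $\delta'>0$ so that $\vartheta=1$ on the $2\delta'$-neighbourhood of $\D$, and so that $\zeta_j$ maps the $2\delta'$-neighbourhood of $\D_j$ into $[-1-\frac\delta2,1+\frac\delta2]$. We will apply Proposition~\ref{prop:apriori} with the $\frac{\delta'}2$-neighbourhood of $\D$. Its constants do not depend on $R$. Let
\[
M(x)=\max\Big(\frac1{\delta'}\max_i\operatorname{dist}(x_i,\D),\ \hbar^{1/4}\|\xi\|_s\Big).
\]
Take a partition $\chi_1^2+\chi_2^2=1$ by functions of $M$, with $\chi_1=1$ for $M\le1$ and $\chi_1=0$ for $M\ge2$. Since $|\nabla M|^2\le C\hbar^{-1/2}$, the IMS error is $\O(\hbar^{3/2})$. By Proposition~\ref{prop:apriori},
\[
\mathcal E(\chi_2\Phi)\ge(E_*+c\hbar^{1/2})\|\chi_2\Phi\|^2 .
\]

The function $\chi_1\Phi$ is a sum of pieces $\Phi_\n$ supported in the sectors, and the form splits accordingly. In a sector, $|\nu|\le C\|\xi\|_s$. For $\n\notin\mathcal N$, Proposition~\ref{prop:apriori} therefore gives
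\[
\mathcal E(\Phi_\n)\ge\big(E_*+\hbar(cR^2-C)\big)\|\Phi_\n\|^2\ge(E_{\min}+\hbar)\|\Phi_\n\|^2,
\]
once $R$ is fixed large enough.

Let $\n\in\mathcal N$ and write $\Phi_\n=\varphi\Psi_\n$. On the support of $\varphi$ we have $\|\xi\|_s\le2\hbar^{-1/4}$. By \eqref{Vn},
\[
\mathcal E(\Phi_\n)\ge(E_\n-C\hbar^{5/4})\|\Phi_\n\|^2+\hbar^2\int|\nabla\varphi|^2\Psi_\n^2 .
\]
On this support, the points $\zeta_{j,\n}(x_i)$ of the $j$-th well lie within $\frac\delta2+o(1)$ of $[-1,1]$. Their empirical measure converges weakly to $\sigma_j/Z_j$, uniformly on the support. As this measure has a positive density on $(-1,1)$, the ordered points belong to $\mathcal C_\delta$ for small $\hbar$.

Apply the Brascamp--Lieb inequality on the product of the sets $\mathcal C_\delta$, which has probability $1-o(1)$. The maps $\zeta_{j,\n}$ are uniformly bi-Lipschitz on $I_j$, so
\[
\hbar\int|\nabla\varphi|^2\Psi_\n^2\ge c\Big(\|\Phi_\n\|^2-2\langle\Phi_\n,\Psi_\n\rangle^2\Big).
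\]
By orthogonality, $\langle\Phi_\n,\Psi_\n\rangle=\langle\Phi,(\chi_1-\chi_0)\Psi_\n\rangle$. This is $o(1)\|\Phi\|$, by \eqref{rigid} and \eqref{moments}. The set $\mathcal N$ has bounded cardinality, and summing the estimates proves the claim.
\end{proof}

\subsection{End of the proof}

By Proposition~\ref{prop:quasi}, $E_0\le E_{\min}+C\hbar^2$. Decompose
\[
\Psi=\sum_{\n\in\mathcal N}c_\n\widetilde\Psi_\n+\Psi^\perp,\qquad c_\n=\langle\Psi,\widetilde\Psi_\n\rangle\ge0 .
\]
Since $(H-E_0)\Psi=0$ and $\Psi^\perp$ is orthogonal to each $\widetilde\Psi_\n$, Propositions~\ref{prop:quasi} and~\ref{prop:gap} give
\[
c\hbar\|\Psi^\perp\|^2\le\langle\Psi^\perp,(H-E_0)\Psi^\perp\rangle=-\sum_\n c_\n\langle\Psi^\perp,(H-E_\n)\widetilde\Psi_\n\rangle\le C\hbar^2\|\Psi^\perp\| .
\]
Thus $\|\Psi^\perp\|\le C\hbar$. Set $p_\n=c_\n^2/\sum_{\n'}c_{\n'}^2$. The $\widetilde\Psi_\n$ have disjoint supports, and $\widetilde\Psi_\n^2$ is within $Ce^{-N^c}$ of $\pi_\n$ in $L^1$. This proves the first part of Theorem~\ref{thm:multi}.

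Next,
\[
(E_\n-E_0)\,c_\n=-\langle\Psi,(H-E_\n)\widetilde\Psi_\n\rangle=\O(\hbar^2).
\]
One of the $c_\n$ is bounded below, so $E_0\ge E_{\min}-C\hbar^2$. Hence $E_0=E_{\min}+\O(\hbar^2)$, which is the third part. The same identity now gives $c_\n(E_\n-E_{\min})\le C\hbar^2$, which is the second part.

If $\ell=1$, the set $\mathcal N$ has a single element, and Theorem~\ref{thm:one} follows. \qed

\section{Fluctuations -- Proof of Theorem~\ref{thm:clt} and Corollary~\ref{cor:local}}\label{sec:fluct}

\subsection{Smooth statistics}

Let $v$ be associated with $f$ by Proposition~\ref{prop:expand}. In the sector $\n$ we have
\[
Y:=\xi(\mathcal Mv)=\xi(f)-\sum_j\nu_j\hat f_{j,0}.
\]
Define
\[
m(f)=\int\Big(\frac{1-g}2v'+v\tau'\Big)\rho,\qquad \varsigma^2=\frac12\int f'v\,\rho .
\]
Expand $f\circ\zeta_j^{-1}=\hat f_{j,0}+2\sum_{k\ge1}\hat f_{j,k}T_k$ on $[-1,1]$. By \eqref{MXi} and Lemma~\ref{lem:master}, $gh_j\tilde v=2\sum_k\hat f_{j,k}T_k'/k$ there. Since $\int T_k'T_l'\,\dd\sigma_0=\frac{k^2}2\delta_{kl}$, we find $\varsigma^2=\frac2\beta\Sigma^2(f)$.

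By \eqref{div}, \eqref{Lambda} and \eqref{varpi},
\[
\hbar\Psi_\n^{-2}\operatorname{div}(\Psi_\n^2\mathbf v)=\mathcal B_v+2\int v\varpi\,\dd L=-2Y+2m(f)+\O\big(\hbar(1+\|\xi\|_s)^2\big).
\]
For real $t$, the integral of $\operatorname{div}(e^{itY}\widetilde\Psi_\n^2\mathbf v)$ vanishes. The derivative of the cutoff is negligible by \eqref{rigid}. With \eqref{moments} we obtain, locally uniformly in $t$,
\[
\int e^{itY}\big(Y-m(f)-it\varsigma^2\big)\widetilde\Psi_\n^2=o(1).
\]
Solving this differential equation for the characteristic function of $Y$ gives
\[
\int e^{itY}\widetilde\Psi_\n^2=e^{itm(f)-t^2\varsigma^2/2}+o(1).
\]
Together with Theorem~\ref{thm:multi}, this proves Theorem~\ref{thm:clt} for imaginary $\eta$.

It remains to bound exponential moments under $\mathbb P$. For $t>0$, the function $\varphi=e^{t\|\xi\|_s}$ is bounded and Lipschitz on $\R^N$. Hence
\[
\mathcal E(\varphi\Psi)-E_0\|\varphi\Psi\|^2=\hbar^2\,\E|\nabla\varphi|^2\le C\hbar t^2\,\E\varphi^2 .
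\]
Since $E_0\le E_*+C\hbar$, Proposition~\ref{prop:apriori} yields
\[
\E\Big[e^{2t\|\xi\|_s}\Big(c\min(\hbar^{-1},\|\xi\|_s^2)-C(1+t^2)\Big)\Big]\le0 .
\]
For small $\hbar$, the inner bracket is at least $1$ as soon as $\|\xi\|_s$ exceeds a constant depending on $t$. It follows that $\E e^{2t\|\xi\|_s}\le C_t$. Both sides in Theorem~\ref{thm:clt} are therefore locally bounded entire functions of $\eta$, uniformly as $\hbar\to0$. Vitali's theorem completes the proof. \qed

\subsection{Local statistics}

By Theorem~\ref{thm:one}, every event $B$ satisfies $\mathbb P(B)\le2\int_B\pi_N+CN^{-2}$. Also $\zeta_1(\gamma_i)=\bar\gamma_i$ and $\zeta_\hbar=\zeta_1+\O(1/N)$. The first claim of Corollary~\ref{cor:local} thus follows from \eqref{rigid}.

For the other two we use \cite[Theorem 1.5]{BFG}, valid for all $\beta>0$ and smooth regular one-cut potentials. It states that finitely many consecutive gaps in the bulk, and finitely many points at an edge, have asymptotically the same law as in the Gaussian $\beta$-ensemble. The scaling factor is the derivative of the monotone map between the two equilibrium measures.

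For the Gaussian ensemble, the edge points converge to the spectrum of the stochastic Airy operator $-\partial_t^2+t+\frac2{\sqrt\beta}B'(t)$, where $B$ is a Brownian motion \cite{RRV}. This holds in the variable $t$ in which the mean density is $\sqrt t/\pi$.

By Theorem~\ref{thm:one} these limits pass to $(\zeta_\hbar(x_i))$. By rigidity, we can linearise $\zeta_\hbar$ at $\gamma_i$ or at $x_1^+$. The normalisations are then read from the density $\rho/\hbar$, which near $x_1^+$ is equivalent to $\frac2{\pi\beta\hbar}\big(V'(x_1^+)(x_1^+-x)\big)^{1/2}$. \qed

\end{document}
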